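\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ad}{\operatorname{ad}}

\title{The size of the deformation space of non-orientable hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

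\begin{abstract}
Let $M^3$ be a hyperbolic 3-manifold of finite volume with $k$ non-orientable and $l$ orientable cusps. Durán Batalla and Porti proved that its variety of representations in $\mathrm{Isom}(\Hy)$ is locally $\R^k\times\C^l$ at the holonomy, and that the deformation space of an ideal triangulation maps to it by squaring the coordinates. We prove that this description holds on a polydisc of universal radius, with a universal bi-Lipschitz bound on the deformation of the metric. The constants depend neither on $M^3$ nor on the number of cusps. For a triangulation, the radius depends only on the smallest dihedral angle. As a consequence, we obtain filling and drilling theorems whose hypotheses are checked on each cusp or geodesic separately. We also show that the radius is optimal up to a constant factor, even for cusps with arbitrarily large embedded neighborhoods.
\end{abstract}

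\section{Introduction}

Let $M^3$ be a connected hyperbolic three-manifold, complete and of finite volume, with at least one cusp. Set $\Gamma=\pi_1(M^3)$ and $G=\mathrm{Isom}(\Hy)$. In the orientable case, Thurston \cite{Thurston} showed that the structure has one complex parameter of deformation per cusp. These parameters can be seen in the space $\mathcal R(\Gamma,G)$ of conjugacy classes of representations. Following Neumann and Zagier \cite{NZ}, they can also be seen in the space $\Def(M^3,\Delta)$ of positively oriented solutions of the compatibility equations of a geometric ideal triangulation $\Delta$. For the existence of such triangulations, see Ge \cite{Ge}.

The non-orientable case is due to Durán Batalla and Porti \cite[Theorems~1.1 and~3.11]{DP}. If $M^3$ has $k$ Klein bottle cusps and $l$ torus cusps, both spaces are locally $\R^k\times\C^l$ at the complete structure, and the holonomy map squares every coordinate. A Klein bottle cusp thus has two kinds of deformations, called type~I and type~II, and only the first comes from the triangulation. This is a statement about germs, and it gives no lower bound for the size of the neighborhoods. Our aim is to show that the size does not depend on the manifold.

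We first fix coordinates. Orient the universal covering, and choose a non-trivial peripheral element $\gamma$ for each cusp. For a Klein bottle cusp with group $\langle a,b\mid aba^{-1}=b^{-1}\rangle$, we require $\gamma$ to be a power of $a^2$ or of $b$. Let $u$ be the complex length of $\gamma$, so that its holonomy has trace $\pm2\cosh(u/2)$ and $u=0$ for the complete structure. On $\Def(M^3,\Delta)$, $u$ is the logarithm of the derivative of the holonomy. For representations only $u^2$ is defined. We use the following coordinates, of which $t$ and $x$ are real:
\[
\begin{array}{l|c|c}
 & \Def(M^3,\Delta) & \mathcal R(\Gamma,G)\\ \hline
\text{Klein bottle, $\gamma$ a power of $a^2$} & t=u & x=u^2\\
\text{Klein bottle, $\gamma$ a power of $b$} & t=u/i & x=-u^2\\
\text{torus} & v=u & z=u^2
\end{array}
\]
Write $P(r)=(-r,r)^k\times D(r)^l$, where $D(r)\subset\C$ is the open disc of radius $r$. Let $M_0\subset M^3$ be the compact core bounded by the horospherical sections on which the elements $\gamma$ have length $1/3$. Our main result follows; orientable manifolds are allowed.

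\begin{Theorem}\label{Thm:main}
There are universal constants $\varepsilon,C>0$ such that the following holds, for every $M^3$ and every choice of the elements $\gamma$.
\begin{enumerate}[(a)]
\item If $\Delta$ is a geometric ideal triangulation with dihedral angles at least $\delta$, then $(t,v)$ is a homeomorphism from a neighborhood of the complete structure in $\Def(M^3,\Delta)$ onto $P(\varepsilon\delta^4)$.
\item The map $(x,z)$ is a homeomorphism from a neighborhood of the holonomy in $\mathcal R(\Gamma,G)$ onto $P(\varepsilon)$. Each point of this neighborhood is the holonomy of a hyperbolic metric on $M_0$ that is $\exp(C\|(x,z)\|_\infty)$-bi-Lipschitz to the original one.
\end{enumerate}
In these coordinates, the holonomy map is $(t_1,\dots,t_k,v_1,\dots,v_l)\mapsto(t_1^2,\dots,t_k^2,v_1^2,\dots,v_l^2)$.
\end{Theorem}

The closest earlier result is due to Hodgson and Kerckhoff \cite{HKshape}, for orientable manifolds. They reach all generalized Dehn filling coefficients whose normalized lengths satisfy $\sum_j \hat L_j^{-2}<(7.5832)^{-2}$. To first order this is a bound on $\sum_jA_j|z_j|$, where $A_j$ is the area of the $j$-th section when $\gamma$ has length one. Theorem~\ref{Thm:main} replaces this weighted sum by $\max_j|z_j|$. The bi-Lipschitz theorems of Brock--Bromberg \cite{BBdensity} and Futer--Purcell--Schleimer \cite{FPS} also bound a sum over all cusps or geodesics. Hamenstädt and Jäckel \cite{HJ} allow any number of them, provided that they are sparsely distributed. Small cone angles on Klein bottle cusps can be reached with the orbifold theorem and Kojima's theorem \cite{Kojima}, but that route gives neither an open set in the torus directions nor a metric estimate. Unlike \cite{HKshape,FPS}, we do not compute the constants.

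In Section~\ref{S:Completion} we deduce filling and drilling theorems with a separate hypothesis for each cusp or geodesic, and with no sparsity assumption. The gain is already visible for one Klein bottle cusp. The range of cone angles grows linearly with the aspect ratio of the cusp, whereas \cite{HKshape}, applied to the orientation covering, gives its square root. Coverings of the Gieseking manifold show that linear growth is optimal.

The $2\pi$-theorem of Gromov and Thurston \cite{BH} suggests a stronger statement. If the cusps have disjoint embedded neighborhoods whose boundaries have systole at least $L$, one would expect a radius of order $L^2$ in (b). This is false: the radius need not grow at all.

\begin{Theorem}\label{Thm:optimal}
Let $L>0$. Every orientable cusped hyperbolic 3-manifold of finite volume has a finite covering with distinct cusps $T_0,T_1,\dots,T_m$, and possibly others, such that:
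\begin{enumerate}[(a)]
\item The cusps $T_1,\dots,T_m$ have disjoint embedded horospherical neighborhoods, whose boundaries have systole at least $L$.
\item Take each $\gamma$ to be a shortest peripheral element. The deformation with parameters $z_1,\dots,z_m$, the other parameters being zero, has no analytic continuation to $D(600)^m$ through holonomies of hyperbolic structures in which $T_0$ is a complete cusp.
\end{enumerate}
\end{Theorem}

The proof of Theorem~\ref{Thm:main} rests on an $L^\infty$ estimate for infinitesimal deformations. It starts from the Bochner formula of Hodgson--Kerckhoff \cite{HKrigidity}. As Brock and Bromberg observed \cite{BBinflex}, this formula makes the energy decay like $e^{-2r}$ with the distance $r$ from the boundary. Volume may grow like $e^{2r}$, so the contributions of many cusps cannot be summed directly. The new point is that each cusp absorbs a definite proportion of the minimizing geodesics that reach it, so that the sum is bounded even at the critical exponent (Lemma~\ref{Lemma:weight}). The principle that short loops force a definite loss goes back to McMullen's work on Poincaré series \cite{McMullen}.

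Section~\ref{S:Ends} introduces a model for deformed cusps, and Section~\ref{S:Infinitesimal} contains the $L^\infty$ estimate. We prove part (b) of Theorem~\ref{Thm:main} in Section~\ref{S:Reps} and the rest in Section~\ref{S:Triangulations}. Section~\ref{S:Completion} treats completions, filling and drilling. The examples, including Theorem~\ref{Thm:optimal}, are in Section~\ref{S:Examples}. Throughout, $C$ denotes a universal constant that may change from line to line.

\section{Structures with standard ends}\label{S:Ends}

We need a model that passes analytically from a cusp to a tube. For $s\in\C$, set
\[
e_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad e_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad K_s=e_++\frac s4\,e_- .
\]
In the upper half-space model, consider the map $(w,y)\mapsto\exp(wK_s)\cdot(0,y)$, for $w=w_1+iw_2\in\C$, $y>0$ and $|s|y^2<4$. It is a local diffeomorphism, and it pulls the hyperbolic metric back to
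\begin{equation}\label{eqn:model}
g_s=\frac{dy^2+\big|dw+\frac14\bar s\,y^2\,d\bar w\big|^2}{y^2}.
\end{equation}
For $s=0$ this is the upper half-space. For $s=u^2\ne0$, the substitution
\begin{equation}\label{eqn:cyl}
uw=h+i\theta,\qquad e^r=\frac2{|u|y}
\end{equation}
turns $g_s$ into $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dh^2$, the metric around the geodesic with end-points $\pm2/u$. The translation $w\mapsto w+\lambda$ has holonomy $\exp(\lambda K_s)$, of complex length $\lambda u$.

Let $W$ be a compact core of $M^3$, and let $W^+$ be its orientation covering, or $W$ itself if $M^3$ is orientable. Each torus of $\partial W^+$ carries a lift of one of the chosen elements, which we also call $\gamma$.

\begin{Definition}
A hyperbolic metric on $W$ has \emph{standard ends} if its lift to $W^+$ extends smoothly, and compatibly with the orientations, after attaching to each boundary torus a piece
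\[
\big((\C/\Lambda)\times\{y\ge2,\ |s|y^2<4\},\ g_s\big).
\]
Here $|s|<1/100$, and $\Lambda$ is a lattice in which $\gamma$ is the translation by $1$. Both $s$ and $\Lambda$ depend on the torus.
\end{Definition}

We write $W^+_Y$ for $W^+$ together with the part $y\le Y$ of the ends. The deck transformation extends to $W_Y^+$, and the quotient is denoted by $W_Y$. We write $\|s\|$ for the maximum of $|s|$ over the ends.

Orientation reversing isometries conjugate traces. Hence $s$ is real over a Klein bottle, and it takes conjugate values on the two tori over a torus. The parameters $s=u^2$ therefore amount to a point $(x,z)\in\R^k\times\C^l$. By Shimizu's lemma, the horoballs on whose boundary $\gamma$ has length $1$ have disjoint interiors. So the complete structure has standard ends with $s=0$, and then $W_3=M_0$.

\begin{Lemma}\label{Lemma:holonomy}
Let $\rho\colon\pi_1(W^+)\to\mathrm{PSL}(2,\C)$ be the oriented holonomy of a metric with standard ends.
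\begin{enumerate}[(a)]
\item $\rho$ preserves no ideal point and no geodesic. In particular, it is irreducible and has trivial centralizer in $\mathrm{PSL}(2,\C)$.
\item No orientation reversing isometry conjugates $\rho$ to the oriented holonomy of a metric on $W$ with standard ends.
\end{enumerate}
\end{Lemma}

\begin{proof}
The area element at level $y$ is $(1-|s|^2y^4/16)\,y^{-2}\,dw_1dw_2$. Integrating it gives
\begin{equation}\label{eqn:volarea}
\vol(W^+_{10})>\area(\partial W^+_{10}).
\end{equation}
The gradient of a Busemann function, and the field $\tanh r\,\partial_r$ around a geodesic, both have divergence $2$ and norm at most $1$. If $\rho$ preserved one of them, it would descend to $W^+_{10}$, and the divergence theorem would contradict \eqref{eqn:volarea}. This proves (a).

The same fields provide, for each boundary torus $T$, a primitive $\alpha_T$ of the volume form of $\Hy$ that is invariant by $\rho(\pi_1T)$ and satisfies $|\alpha_T|\le1/2$. For a $\rho$-equivariant map $D$ from the universal covering to $\Hy$, consider
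\[
\int_{W^+_{10}}D^*\vol-\sum_T\int_TD^*\alpha_T .
\]
Any two such maps are equivariantly homotopic, so by Stokes' theorem this number depends only on $\rho$. By \eqref{eqn:volarea}, it is positive when $D$ is an orientation preserving developing map of a metric with standard ends, and negative when $D$ is an orientation reversing one. This proves (b).
\end{proof}

\section{Infinitesimal deformations}\label{S:Infinitesimal}

In this section $W$ is oriented and has a metric with standard ends. Let $E$ be the flat bundle of germs of Killing fields. On an end we trivialize $E$ by $\mathrm{Ad}\exp(wK)$, where $K=K_s$, so that
\[
d_E\sigma=d\sigma+[K,\sigma]\,dw .
\]
The section $K$ is parallel. Varying $s$ and $\Lambda$ gives the closed form
\begin{equation}\label{eqn:variation}
\frac{\dot s}4\,e_-\,dw+K\,d\dot w,
\end{equation}
which is the derivative of $K\,dw$. Here $\dot w$ is a real linear function of $w$ that vanishes at $w=1$. As $\tr(Ke_-)=1$, the variation of $s$ along the class of a closed form $\omega$ is
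\[
\dot s=4\int_\gamma\tr(K\omega).
\]
For $c\in H^1(W;E)$, let $\|c\|$ be the infimum of $\|\omega\|_{C^4(W_3)}$ over the closed forms that represent $c$. It vanishes only for $c=0$. All $C^j$-norms are supremum norms for the hyperbolic metric. The goal of this section is the following estimate.

\begin{Proposition}\label{Prop:estimate}
There is a universal $\varepsilon>0$ such that, if $\|s\|\le\varepsilon$, then $\|c\|\le C\|\dot s\|$ for all $c\in H^1(W;E)$.
\end{Proposition}

\subsection{Harmonic forms}

We use the formalism of \cite{HKrigidity}. A Killing field is determined by its value and its rotation vector at a point. This identifies $E$ with $TW\otimes\C$, and
\[
d_E\sigma(X)=\nabla_X\sigma-i\,X\times\sigma .
\]
An $E$-valued 1-form is then written $\omega=\eta+i\zeta$, where $\eta$ and $\zeta$ are endomorphisms of $TW$. Set $\sk\omega=\sum_jX_j\times\omega(X_j)$, for an orthonormal frame $(X_j)$. This vector vanishes exactly when $\omega$ is symmetric. From the formula for $d_E$,
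\[
\tr d_E\sigma=\dv\sigma,\qquad \sk d_E\sigma=\curl\sigma+2i\sigma .
\]
Closed forms are locally exact, so they satisfy $\dv\sk\omega=2i\tr\omega$. Thus a closed symmetric form is traceless. We call such a form \emph{harmonic}.

\begin{Lemma}\label{Lemma:bochner}
Let $\omega=\eta+i\zeta$ be harmonic, and let $\beta(X,X')=\langle\eta X,\zeta X'\rangle-\langle\eta X',\zeta X\rangle$.
\begin{enumerate}[(a)]
\item We have $d\beta=|\omega|^2\vol$ and $|\beta|\le\frac12|\omega|^2$.
\item If $p$ is at distance more than $3$ from the boundary of the domain of $\omega$, then
\[
\sum_{j\le4}|\nabla^j\omega(p)|^2\le\frac C{\vol B(p,1)}\int_{B(p,1)}|\omega|^2 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) is known \cite{HKrigidity,BBinflex}. We include the computation because the constant $\frac12$ is essential. The equation $d_E\omega=0$ reads
\[
d^\nabla\eta(X,X')=X'\times\zeta X-X\times\zeta X',\qquad d^\nabla\zeta(X,X')=X\times\eta X'-X'\times\eta X .
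\]
Hence
\[
d\beta=\langle d^\nabla\eta\wedge\zeta\rangle-\langle\eta\wedge d^\nabla\zeta\rangle=\big(\tr(\eta^2)-(\tr\eta)^2+\tr(\zeta^2)-(\tr\zeta)^2\big)\vol=|\omega|^2\vol .
\]
In an orthonormal frame,
\[
\beta(X_1,X_2)=(\eta_{11}-\eta_{22})\zeta_{12}-\eta_{12}(\zeta_{11}-\zeta_{22})+\eta_{13}\zeta_{23}-\eta_{23}\zeta_{13}.
\]
Expand this into six products, and bound each by half the sum of the squares of its factors. This gives $|\beta|\le\frac12|\omega|^2$.

For (b), the operator $d_E$ has injective symbol on symmetric traceless forms. Pull $\omega$ back by $\exp_p$ to a ball of radius $3$ in $\Hy$. Elliptic estimates bound the left hand side by $C$ times the integral of $|\omega|^2$ over the concentric unit ball. This integral is at most $n\int_{B(p,1)}|\omega|^2$, where $n$ is the largest number of preimages in the unit ball of a point of $B(p,1)$. By lifting paths of length at most $2$, every point of $B(p,1)$ has at least $n$ preimages in the ball of radius $3$. So $n\vol B(p,1)\le C$.
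\end{proof}

\begin{Lemma}\label{Lemma:gauge}
Let $\omega$ be a closed form on $W_{10Y}$. There is a cohomologous harmonic form $\omega'$ with
\[
\sup_{W_Y}|\omega'-\omega|\le C\|\sk\omega\|_{C^2(W_{10Y})}.
\]
When $s=0$, this also holds for $Y=\infty$.
\end{Lemma}

\begin{proof}
Solve $(\nabla^*\nabla+2)V=-\sk\omega$ with $V=0$ on $\partial W_{10Y}$. The maximum principle gives $2\sup|V|\le\sup|\sk\omega|$. Interior Schauder estimates, applied to the pull-backs to unit balls of $\Hy$, give $\|V\|_{C^3(W_Y)}\le C\|\sk\omega\|_{C^2}$. Set
\[
\sigma=\curl V-2iV+\tfrac i2\nabla\dv V .
\]
Since $\mathrm{Ric}=-2$, the Weitzenböck formula gives
\[
\curl\sigma+2i\sigma=\curl\curl V-\nabla\dv V+4V=(\nabla^*\nabla+2)V=-\sk\omega .
\]
So $\omega'=\omega+d_E\sigma$ is harmonic. For $Y=\infty$, take a limit of these solutions $V$.
\end{proof}

\subsection{Extension over the ends}

\begin{Lemma}\label{Lemma:extension}
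Let $Y\ge3$ and $\|s\|Y^2\le1$. A closed form $\omega$ on $W_3$ is cohomologous to a closed form $\omega^\sharp$ defined on $W_Y$, such that $\|\omega^\sharp\|_{C^2(W_3)}\le C\|\omega\|_{C^4(W_3)}$ and, on each end,
\[
\Big\|\omega^\sharp-\frac{\dot s}4e_-\,dw\Big\|_{C^2(\{3\le y\le Y\})}\le C\|\omega\|_{C^4(W_3)} .
\]
In particular $\|\omega^\sharp\|_{C^2(W_Y)}\le C\big(\|\omega\|_{C^4(W_3)}+Y^2\|\dot s\|\big)$.
\end{Lemma}

\begin{proof}
Normalize $\|\omega\|_{C^4(W_3)}=1$, so that $|\dot s|\le C$. We first work on the collar $2\le y\le3$ of one end.

Consider the operator $\mathcal L=\partial_{w_1}+\ad K$ on 1-periodic functions of $w_1$ with values in $\mathfrak{sl}(2,\C)$. The eigenvalues of $\ad K$ are $0$ and $\pm u$, so $\mathcal L$ is uniformly invertible on functions of mean zero. On constants, its kernel is $\C K$ and its image is $\{A\mid\tr(KA)=0\}$. Since $\int_0^1\tr(K\omega(\partial_{w_1}))\,dw_1=\dot s/4$, we can solve
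\[
\mathcal L\sigma=\omega(\partial_{w_1})-\frac{\dot s}4e_- .
\]
We do so with a fixed translation invariant right inverse of $\mathcal L$ on its image, so that $\sigma$ is defined on the collar and $\|\sigma\|_{C^4}\le C$.

The form $\omega-d_E\sigma-\frac{\dot s}4e_-dw$ is closed and vanishes on $\partial_{w_1}$. Hence its other two components lie in the kernel of $\mathcal L$. It therefore equals $K\,dQ$, for a function $Q(w_2,y)$ whose differential is periodic in $w_2$ and satisfies $\|dQ\|_{C^3}\le C$.

Next we smooth $Q$ at scale $y$. Fix a compactly supported smooth function $\vartheta$ with integral $1$, and set
\[
Q^\sharp(w_2,y)=\int_\R Q(w_2+yr,2)\,\vartheta(r)\,dr\qquad(y\ge2).
\]
On the collar, $Q^\sharp-Q$ is periodic and bounded in $C^3$. The Euclidean derivatives of $Q^\sharp$ of order $j\ge1$ are $O(y^{1-j})$. So in the hyperbolic metric, $dQ^\sharp$ and its covariant derivatives are $O(y)$. On the other hand $|e_+|=O(1/y)$ and $|e_-|=O(y)$, and likewise for their derivatives. As $|s|y^2\le1$, it follows that $K\,dQ^\sharp$ is bounded in $C^2$, while $e_-dw$ is $O(y^2)$ in $C^2$.

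Finally, cut off $\sigma+(Q-Q^\sharp)K$ so that it vanishes near $y=2$ and is unchanged near $y=3$, and subtract its differential from $\omega$. The result extends over the end as $\frac{\dot s}4e_-dw+K\,dQ^\sharp$.
\end{proof}

\subsection{A weight with critical decay}

The next lemma is the reason why the number and the areas of the cusps play no role.

\begin{Lemma}\label{Lemma:weight}
For each $Y\ge100$ there is $\varepsilon(Y)>0$ with the following property. If $\|s\|\le\varepsilon(Y)$ and $p\in W_3$, there is a positive Lipschitz function $\varphi$ on $W_Y$ such that $\varphi=1$ on $B(p,1)$, $|\nabla\varphi|\le2\varphi$, and
\[
\int_{\partial W_Y}\varphi\le\frac C{Y^2}\vol B(p,1).
\]
The constant $C$ does not depend on $Y$.
\end{Lemma}

\begin{proof}
Fix a smooth function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Replacing $s$ by $\chi(y/Y)s$ in \eqref{eqn:model} extends $W_Y$ to a complete manifold. It is hyperbolic outside the union $Z$ of the regions $Y\le y\le2Y$. On the ends, its metric is $\kappa$-close to $g_0$ and satisfies $\mathrm{Ric}\ge-2-\kappa$, where $\kappa$ is as small as we wish when $\varepsilon(Y)$ is small. Let $d$ be the distance to $p$ in this manifold, and set
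\[
\varphi=\min(1,e^{2-2d}),\qquad F(y)=\sum_{\text{ends}}\int_{\C/\Lambda}\varphi(w,y)\,dw_1dw_2 .
\]
Put $y_0=100$. Notice that $B(p,3)$ lies in the interior of $W_{y_0}$.

\medskip\noindent\textbf{Step 1: $\varphi$ is almost subharmonic.} Since $d$ is locally semiconcave away from $p$, the Laplacian $\dv\nabla\varphi$ is a measure. Let $\mu$ be the total mass of its negative part. We claim that
\begin{equation}\label{eqn:mass}
\mu\le C\vol B(p,1)+2\kappa\int_Z\varphi .
\end{equation}
We use the Riccati inequality as Petersen and Wei do in \cite{PW}. Along a minimizing geodesic from $p$, for $r\ge1$, let $J(r)$ be the volume density and $\psi=\max(J'/J-2,0)$. Then
\[
\psi'\le-2\psi-\psi^2/2+\kappa1_Z,\qquad\psi(1)=2\coth1-2<1,
\]
so $\psi\le1$. Moreover $(\varphi J)'\le\psi\varphi J$, and therefore $(\psi\varphi J)'\le(\kappa1_Z-\psi)\varphi J$. Integrating up to the cut point, and then over all directions, gives
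\[
\int_{d>1}\psi\varphi\le\area\partial B(p,1)+\kappa\int_Z\varphi .
\]
Off the cut locus, $\dv\nabla\varphi\ge-2\psi\varphi$ on $\{d>1\}$. The cut locus contributes a non-negative measure, and the sphere $d=1$ contributes $-2\area\partial B(p,1)$. As $\area\partial B(p,1)\le C\vol B(p,1)$, this proves \eqref{eqn:mass}.

\medskip\noindent\textbf{Step 2: $F$ decays.} We claim that
\begin{equation}\label{eqn:decay}
F(y)\le Cy^{-1/2}F(y_0)\qquad(y\ge y_0).
\end{equation}
A minimizing geodesic from $p$ to $(w,y)$ crosses the level $y_0$ of that end for the last time at a point $(w',y_0)$. Lift the remaining segment to the universal covering of the end. For $\kappa$ small, its length is at least $\frac34d_0$, where $d_0$ is the $g_0$-distance between its end-points. Also $e^{-d_0}\le2yy_0/(|w-w'|^2+y^2)$. Hence
\[
\varphi(w,y)\le C\varphi(w',y_0)\,k_y(w_2'-w_2),\qquad\text{where } k_y(r)=\Big(\frac y{r^2+y^2}\Big)^{3/2}.
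\]
The function $\log\varphi(\cdot,y_0)$ is uniformly Lipschitz, and it is \emph{1-periodic in $w_1$}. Thus $\varphi(w',y_0)\le C\varphi(w+ir,y_0)$ whenever $|w_2+r-w_2'|\le1$. Since $k_y$ changes by a bounded factor on unit intervals,
\[
\varphi(w,y)\le C\int_\R\varphi(w+ir,y_0)\,k_y(r)\,dr .
\]
Now integrate over $\C/\Lambda$ and use $\int_\R k_y=2y^{-1/2}$ to get \eqref{eqn:decay}.

\medskip\noindent\textbf{Step 3: the flux into the ends.} By \eqref{eqn:decay}, there is a universal $y_1>y_0$ with $F(y_1)\le F(y_0)/2$. For almost every $y$, the outward flux of $\nabla\varphi$ through the union of the tori at level $y$ is
\[
F'(y)/y+O\big(\kappa F(y)/y^2\big).
\]
By the divergence theorem, this flux is at least $-\mu$. Multiply by $y$ and integrate from $y_0$ to $y_1$. Using \eqref{eqn:decay}, we get
\[
\tfrac12F(y_0)\le C\mu+C\kappa F(y_0).
\]
By \eqref{eqn:decay} again, $\int_Z\varphi\le CF(y_0)$. So for $\kappa$ small, \eqref{eqn:mass} gives $F(y_0)\le C\vol B(p,1)$. The lemma follows, because $\int_{\partial W_Y}\varphi\le F(Y)/Y^2\le CF(y_0)/Y^2$.
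\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:estimate}]
Let $Y\ge100$, and assume $\|s\|\le\min(\varepsilon(Y),(10Y)^{-2})$. By Lemmas~\ref{Lemma:extension} and~\ref{Lemma:gauge}, $c$ has a harmonic representative $\omega$ with
\[
\sup_{W_Y}|\omega|\le C\big(\|c\|+Y^2\|\dot s\|\big).
\]
Given $p\in W_3$, take $\varphi$ as in Lemma~\ref{Lemma:weight}. By Stokes' theorem and Lemma~\ref{Lemma:bochner}(a),
\[
\int_{W_Y}\varphi|\omega|^2=\int_{\partial W_Y}\varphi\beta-\int_{W_Y}d\varphi\wedge\beta
\le\frac12\int_{\partial W_Y}\varphi|\omega|^2+\int_{W_Y\setminus B(p,1)}\varphi|\omega|^2 .
\]
Therefore
\[
\int_{B(p,1)}|\omega|^2\le\frac C{Y^2}\vol B(p,1)\,\sup_{W_Y}|\omega|^2 .
\]
As $p$ is arbitrary, Lemma~\ref{Lemma:bochner}(b) gives
\[
\|c\|\le\|\omega\|_{C^4(W_3)}\le\frac CY\big(\|c\|+Y^2\|\dot s\|\big).
\]
Here $C$ does not depend on $Y$, so we conclude by fixing $Y\ge2C$.
\end{proof}

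\section{The variety of representations}\label{S:Reps}

We again allow $W$ to be non-orientable, and we take $\varepsilon$ from Proposition~\ref{Prop:estimate}. Let $\mathcal S$ be the space of metrics on $W$ with standard ends and $\|s\|<\varepsilon$, modulo diffeomorphisms homotopic to the identity, with the smooth topology. Let $\mathrm{dist}(g,g')$ be the infimum of the logarithms of the bi-Lipschitz constants of homeomorphisms $(W_3,g)\to(W_3,g')$ that are homotopic to the identity. By the Arzelà--Ascoli theorem, this is a distance on $\mathcal S$. The following statement contains Theorem~\ref{Thm:main}(b).

\begin{Theorem}\label{Thm:chart}
The map $(x,z)\colon\mathcal S\to P(\varepsilon)$ is a homeomorphism, and
\[
\mathrm{dist}(g,g')\le C\|s(g)-s(g')\| .
\]
The holonomy is a homeomorphism from $\mathcal S$ onto an open subset of $\mathcal R(\Gamma,G)$. When $M^3$ is orientable, it depends holomorphically on $s$.
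\end{Theorem}

\begin{proof}
\textbf{Local coordinates.} Let $g\in\mathcal S$, and let $\rho$ be the oriented holonomy of $W^+$, which has $n$ boundary tori. It lifts to $\mathrm{SL}(2,\C)$ by \cite{Culler}. It is irreducible by Lemma~\ref{Lemma:holonomy}, and non-trivial on each torus. By Thurston's bound \cite[Proposition~3.2.1]{CS}, the variety of characters then has dimension at least $n$ at $\rho$. By Proposition~\ref{Prop:estimate}, the map $c\mapsto\dot s$ from $H^1(W^+;E)$ to $\C^n$ is injective. Hence the variety is smooth at $\rho$, and $s$ is a holomorphic chart.

In the non-orientable case we argue as in \cite[Section~3]{DP}. Compose representations with conjugation by a fixed orientation reversing element of $\Gamma$, and with complex conjugation. This defines an involution near $[\rho]$. Since centralizers are trivial, a fixed point has a unique conjugating isometry, which depends analytically on it and extends it to $\Gamma$. In the chart $s$, the involution conjugates the coordinates and exchanges the two that lie over each torus of $\partial W$. So $(x,z)$ is a chart of $\mathcal R(\Gamma,G)$ at the holonomy of $g$.

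For $\rho'$ near $\rho$, the element $\rho'(\gamma)$ has a logarithm near $K_s$. The line $\{K_{s'}\}$ is transverse to the adjoint orbit of $K_s$. Hence this logarithm is conjugate to $K_{s'}$ by a matrix near the identity that depends analytically on $\rho'$. The centralizer of $\exp K_{s'}$ is $\exp(\C K_{s'})$, so the peripheral holonomy is that of a nearby standard end. Orientation reversing peripheral elements send $K_{s'}$ to $\pm K_{s'}$, so they preserve the levels of $y$.

By the Ehresmann--Thurston principle \cite{CEG}, $\rho'$ is the holonomy of a nearby structure, unique up to isotopy and thickening. Requiring the boundary to be the level $y=2$ removes the ambiguity of thickening. Thus both the holonomy and $(x,z)$ are local homeomorphisms on $\mathcal S$.

\medskip\noindent\textbf{The metric estimate.} Take a smooth path in $\mathcal S$. Represent it by a smooth family of metrics on $W_3$, in which the collars $2\le y\le3$ are identified by real linear maps of $w$. Its derivative at a given time is described on $W_3^+$ by a closed form $\omega_0$ that equals \eqref{eqn:variation} on the collars, and $\dot g$ is twice the symmetric part of $\operatorname{Re}\omega_0$.

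By Proposition~\ref{Prop:estimate} and the proof of Lemma~\ref{Lemma:extension}, there is a form $\omega=\omega_0+d_E\sigma$ with $|\omega|\le C\|\dot s\|$ that equals $\frac{\dot s}4e_-dw+K\,dQ^\sharp$ near $\partial W_3^+$. There $\mathcal L\sigma=0$, so $\sigma$ is a function times $K$. Hence the vector field $X=\operatorname{Re}\sigma$ is tangent to the boundary, and it satisfies
\[
|\dot g+L_Xg|\le C\|\dot s\| .
\]
Averaging $X$ over the deck transformation preserves both properties. Composing with the flow of $X$ shows that the speed of the path, for $\mathrm{dist}$, is at most $C\|\dot s\|$.

\medskip\noindent\textbf{Lifting paths.} Suppose that a smooth path $[0,1]\to P(\varepsilon)$ has been lifted to $\mathcal S$ over $[0,1)$. By the metric estimate, the lifted metrics are uniformly bi-Lipschitz to the first one. So their diameters are bounded, their injectivity radii are bounded below, and the marked lattices $\Lambda$ stay in a compact set. Since the ends provide collars of definite width, the metrics converge in $\mathcal S$ along a sequence of times tending to $1$. As $(x,z)$ is a local homeomorphism at the limit, the lift extends to $[0,1]$.

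Consequently $(x,z)\colon\mathcal S\to P(\varepsilon)$ is a covering map. Its fibre over $0$ consists of complete metrics of finite volume, so it is a single point by Mostow--Prasad rigidity. Thus $(x,z)$ is a homeomorphism, and the bound on $\mathrm{dist}$ follows by lifting segments.

Finally, suppose that two points of $\mathcal S$ have holonomies that are conjugate in $G$. By Lemma~\ref{Lemma:holonomy}(b), the conjugating isometry preserves the orientation. So the two points have the same $s$, and they coincide.
\end{proof}

\section{Ideal triangulations}\label{S:Triangulations}

We now prove the remaining assertions of Theorem~\ref{Thm:main}. Assume first that $M^3$ is oriented and has $n$ cusps. For $u\in D(\sqrt\varepsilon)^n$, consider the structure given by Theorem~\ref{Thm:chart} with $s_j=u_j^2$.

Each parabolic point $\xi$ of $\Gamma$ corresponds to a lift of an end, say the $j$-th one. Let $\xi(u)\in\partial_\infty\Hy$ be the point that is $2/u_j$ in the model of that lift, or $\infty$ if $u_j=0$. It is the eigenline of $K_{s_j}$ with eigenvalue $u_j/2$. So the points $\xi(u)$ are equivariant and holomorphic in $u$. If we move $\xi(u)$ to $\infty$, the holonomy of $\gamma$ has derivative $e^{u_j}$.

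\begin{Lemma}\label{Lemma:edges}
There is a universal $c_1>0$ such that, if $\|u\|<c_1\delta^2$ and $\xi,\xi'$ are the end-points of a lifted edge of $\Delta$, then $\xi(u)\ne\xi'(u)$.
\end{Lemma}

\begin{proof}
In the complete structure, place a cusp at $\infty$, with $\gamma$ the translation by $1$. The interior of each triangle of its link is disjoint from its translate, so its inradius is at most $1/2$. As its angles are at least $\delta$, its circumradius is less than $Y=C\delta^{-2}$. We may take $Y\ge3$. The horoball $y\ge Y$ then meets only the edges that end at $\infty$. Hence each edge lies in $W_Y$, except for two vertical rays.

Take a bi-Lipschitz map of $W_3$ given by Theorem~\ref{Thm:chart}, and extend it over the ends as a product, preserving $y$. By \eqref{eqn:model}, it is $(1+CY^2\|u\|^2)$-bi-Lipschitz on $W_{100Y}$. Compose its lift with the new developing map. By lifting geodesic segments, we see that this composition has the same bi-Lipschitz constant on each ball of radius $1/2$ centered in the preimage of $W_{10Y}$.

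Cut the edge at level $10Y$, and divide it into segments of length between $1/8$ and $1/4$. Join the images of consecutive division points by geodesic segments. Then add the rays from the two extreme points to $\xi(u)$ and to $\xi'(u)$. In the model, these rays make an angle $O(Y\|u\|)$ with the vertical direction. So all the angles of the resulting broken geodesic tend uniformly to $\pi$ as $Y\|u\|\to0$. For $Y\|u\|$ smaller than a universal constant, it is a quasi-geodesic, and its end-points are distinct.
\end{proof}

By the lemma, the cross-ratios of the points $\xi(u)$ assign to each tetrahedron a holomorphic edge invariant
\[
D(c_1\delta^2)^n\longrightarrow\C\setminus\{0,1\}.
\]
Its value $z^0$ at $u=0$ is the shape of a triangle with angles at least $\delta$. Hence $|z^0|$ and $|1-z^0|$ lie between $\delta/C$ and $C/\delta$, and $\operatorname{Im}z^0\ge\max(|z^0|,|1-z^0|)\sin\delta$. The complete hyperbolic metric of $\C\setminus\{0,1\}$ has density comparable to $1/(|w|\log(1/|w|))$ near $w=0$, and similarly near the other punctures. So in this metric $z^0$ is at distance at least $\delta^2/C$ from the real axis.

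By the Schwarz--Pick lemma, restricted to lines through the origin, all the tetrahedra remain positively oriented for $\|u\|<c_2\delta^4$, with $c_2>0$ universal. Their invariants satisfy the multiplicative compatibility equations, because they come from an equivariant placement of the vertices. The angle sums are $2\pi$ by continuity. We thus get a map
\[
\Phi\colon D(c_2\delta^4)^n\to\Def(M^3,\Delta),
\]
such that $\Phi(u)$ has logarithmic holonomies $u$ and its holonomy representation has parameters $u_j^2$. In particular $\Phi$ is an embedding. Its image is open. Indeed, a nearby solution has nearby logarithmic holonomies $u'$. By Theorem~\ref{Thm:chart} its holonomy has parameters $(u_j')^2$, and its vertices must be the points $\xi(u')$.

When $M^3$ is non-orientable, apply this construction to the orientation covering. By \cite[Section~2]{DP}, $\Def(M^3,\Delta)$ is the fixed point set of the involution $\iota$ induced by the deck transformation. This involution acts on the logarithmic holonomies by $u\mapsto\bar u$ for a power of $a^2$, by $u\mapsto-\bar u$ for a power of $b$, and by $(u,u')\mapsto(\bar u',\bar u)$ for the two tori over a torus. Hence $\Phi$ commutes with $\iota$ near $0$, and everywhere by analyticity. The fixed points in $D(c_2\delta^4)^n$ are parametrized by $(t,v)\in P(c_2\delta^4)$, and they satisfy $x=t^2$ and $z=v^2$. After decreasing $\varepsilon$, this completes the proof of Theorem~\ref{Thm:main}. \qed

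\section{Completion, filling and drilling}\label{S:Completion}

Take a structure in $\mathcal S$ and attach its full ends. For an end with $s=u^2\ne0$, we read the metric completion from \eqref{eqn:cyl}. For a torus it is the usual completion of Dehn type, whose generalized coefficient is the class $\lambda\in\Lambda\otimes\R$ with $u\lambda=\pm2\pi i$.

For a Klein bottle, $a$ acts on the $w$-plane as a glide reflection, and $a^2$ and $b$ are perpendicular translations. We write $|a^2|$ and $|b|$ for their Euclidean lengths. We recover the two conifolds of \cite[Section~5]{DP}, now with no restriction on the cone angle $\alpha$:
\begin{itemize}
\item If $x>0$ (type I), then $b$ rotates by $\alpha=|u||b|$, and $a$ acts as $(r,\theta,h)\mapsto(r,-\theta,h+|u||a^2|/2)$. The completion is a solid Klein bottle with singular soul.
\item If $x<0$ (type II), then $b$ translates along the axis, and $a$ acts as $(r,\theta,h)\mapsto(r,\theta+\alpha/2,-h)$, where $\alpha=|u||a^2|$. The completion is a disc orbi-bundle with singular soul.
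\end{itemize}

In the next statement, lengths are measured on horospherical sections of the complete structure.

\begin{Corollary}\label{Coro:filling}
There is a universal $L_0$ with the following property. Let $L\ge L_0$, and choose:
\begin{itemize}
\item for each torus cusp, a generalized Dehn filling coefficient whose length is at least $L$ times the systole of the section;
\item for each Klein bottle cusp, either type I and a cone angle $\alpha\le\frac{2\pi}L\max\big(1,\frac{|b|}{|a^2|}\big)$, or type II and a cone angle $\alpha\le\frac{2\pi}L\max\big(1,\frac{|a^2|}{|b|}\big)$.
\end{itemize}
Cusps may also be left complete. Then some structure realizes all these choices at once. Taking each $\gamma$ shortest, it is $(1+C/L^2)$-bi-Lipschitz on $M_0$ to the complete structure.
\end{Corollary}

\begin{proof}
The lattice of a Klein bottle is rectangular, so we can take $\gamma$ to be a shortest translation in every cusp. Let $\lambda_j$ be the chosen coefficient for a torus, and $\frac{2\pi}\alpha b$ or $\frac{2\pi}\alpha a^2$ for a Klein bottle, according to the type. Let $\lambda_j(s)\in\C$ be its image in $\Lambda\otimes\R$ for the structure with parameters $s$. The hypothesis says that $|\lambda_j(0)|\ge L$.

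The bi-Lipschitz bound on the boundary tori gives $|\lambda_j(s)|\ge L/2$ for $\|s\|\le16\pi^2/L^2$, if $L_0$ is large. So $s\mapsto(-4\pi^2/\lambda_j(s)^2)_j$, with entry $0$ for a complete cusp, maps the closure of $P(16\pi^2/L^2)$ to itself. A fixed point, given by Brouwer's theorem, is the required structure.
\end{proof}

A flat torus has area at least $\sqrt3/2$ times the square of its systole. So it is enough that \emph{each} normalized length exceeds a universal constant. There is a similar statement for drilling.

\begin{Corollary}
There is a universal $\ell_0>0$ with the following property. Let $N^3$ be a complete hyperbolic 3-manifold of finite volume, orientable or not. Let $\Sigma$ be a union of any number of closed geodesics, each of length at most $\ell\le\ell_0$. Then the thick part of $N^3$, for a fixed Margulis constant, has a $(1+C\ell)$-bi-Lipschitz embedding in the complete hyperbolic structure on $N^3\setminus\Sigma$.
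\end{Corollary}

\begin{proof}
For $\ell_0$ small, $\Sigma$ is a link, and $M^3=N^3\setminus\Sigma$ is hyperbolic \cite{Kojima}. Around an orientation preserving component, the complex lengths of peripheral elements form a lattice of area at most $2\pi\ell$. So some non-trivial peripheral element $\gamma_0$ has complex length of modulus at most $3\sqrt\ell$. For an orientation reversing component, $\gamma_0=a^2$ has this property. As $3\sqrt\ell<2\pi$, $\gamma_0$ is non-trivial in $\pi_1(N^3)$. For a cusp of $N^3$, take any admissible $\gamma_0$.

Let $\gamma=\gamma_0^q$, where $q$ is a fixed integer such that $2/q$ is less than the Margulis constant. By \eqref{eqn:model}, $\gamma_0$ moves every point with $y\ge2$ by at most $2/q$. So these regions lie in the Margulis tubes and cusps. Their complement has standard ends, with $\|s\|\le9q^2\ell$, and Theorem~\ref{Thm:chart} applies.
\end{proof}

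\section{Examples}\label{S:Examples}

\subsection{Coverings of the Gieseking manifold}

The Gieseking manifold fibers over the circle, and its orientation covering is the figure eight knot exterior. There $a^2$ is the meridian, $b$ is the longitude, and $|b|/|a^2|=2\sqrt3$. Its path of type II structures lifts to the cone structures along the knot \cite[Section~6]{DP}, which collapse to a point when the cone angle reaches $2\pi/3$ \cite{HLM}.

For $q$ odd, the cyclic covering of degree $q$ has a single Klein bottle cusp, with generators $a^q$ and $b$. Its path of type II structures is the lifted one, so it collapses at cone angle $2\pi q/3$. Corollary~\ref{Coro:filling} provides all the angles up to $\pi q/(\sqrt3L_0)$. Hence the linear dependence on the aspect ratio cannot be improved.

\subsection{Large cusps}

We prove Theorem~\ref{Thm:optimal}. The idea is to place many large cusps so that their effects on the shape of $T_0$ add up. Let $\Gamma<\mathrm{PSL}(2,\C)$ be the given lattice. Normalize it so that the stabilizer $P_0$ of $\infty$ is $\mathbb Z+\tau\mathbb Z$, where $1$ is a shortest element and $\operatorname{Im}\tau>0$.

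\medskip\noindent\textbf{The covering.} Fix an integer $q\ge2L$. For each parabolic point $\xi\in\C$, let $P_\xi$ be the group of $q$-th powers in its stabilizer. Choose $c_\xi\in\C$ so that, in the coordinate $c_\xi/(w-\xi)$, a shortest element of $P_\xi$ is the translation by $1$. Set $r_\xi=|c_\xi|$. The non-trivial elements of $P_\xi$ map the exterior of the disc $B(\xi,2r_\xi)$ into that disc.

The horoballs of diameter $r_\xi$ at the points $\xi$ project onto cusp neighborhoods of $\Hy/\Gamma$. By ergodicity of the geodesic flow, almost every vertical geodesic meets infinitely many of them. So almost every point of $\C$ lies in arbitrarily small discs $B(\xi,4r_\xi)$. By Vitali's covering theorem, the interior of a fundamental parallelogram of $P_0$ contains disjoint closed discs $\overline B(\xi_j,4r_j)$ of this family, $j=1,\dots,m$, that cover at least half of its area:
\begin{equation}\label{eqn:vitali}
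32\pi\sum_jr_j^2\ge\operatorname{Im}\tau .
\end{equation}

By the Klein--Maskit combination theorem \cite{Maskit}, $P_0$ and the groups $P_j=P_{\xi_j}$ generate their free product $H$. It is geometrically finite, and these subgroups give all its cusps. Finitely generated subgroups of $\Gamma$ are separable \cite{Agol,Wise}. So $H$ is the intersection of a decreasing sequence of subgroups $\Gamma_\nu$ of finite index. For $\nu$ large, $P_0,\dots,P_m$ are the groups of distinct cusps $T_0,\dots,T_m$ of $M_\nu=\Hy/\Gamma_\nu$. Assertion (a) follows by lifting the cusp neighborhoods of $\Hy/\Gamma$ whose boundaries have systole $1/2$.

Consider the infinitesimal deformation of $M_\nu$ with $\dot s_j=r_j^2/c_{\xi_j}^2$ for $j=1,\dots,m$, and $\dot s=0$ on the other cusps. It has $\|\dot s\|=1$. Let $\dot\tau_\nu$ be the variation of the modulus of $T_0$. We will show that
\begin{equation}\label{eqn:taudot}
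\lim_{\nu\to\infty}|\dot\tau_\nu|\ge\operatorname{Im}\tau/288 .
\end{equation}
This implies (b). Indeed, a continuation to $D(600)^m$ would make the modulus of $T_0$ a holomorphic map to the upper half-plane. The Schwarz lemma would then give $|\dot\tau_\nu|\le\operatorname{Im}\tau/300$.

\medskip\noindent\textbf{A Poincaré series.} Let $\mathbf n(w)=\mathrm{Ad}(\exp we_+)e_-$. It satisfies
\[
\tr(\mathbf n(w)\mathbf n(w'))=-(w-w')^2,\qquad\tr(e_+\mathbf n(w))=1 .
\]
The map that sends a quadratic differential $f\,dw^2$ to the $\mathfrak{sl}(2,\C)$-valued form $f\,\mathbf n(w)\,dw$ is Möbius equivariant. The form $e_-dw$ of Section~\ref{S:Infinitesimal} is the pull-back of $\mathbf n(w)\,dw$ by the vertical projection $\Hy\to\C$. It is harmonic. Indeed, it has weight $2$ under rotations about a vertical geodesic, whereas trace and skew parts have weights $0$ and $1$.

For $\xi=\xi_j$, let $\theta_\xi$ be the form $\frac14\dot s_je_-dw$ of that cusp, extended to all of $\Hy$. Define $\theta_\xi$ for all $\xi$ in $\Xi=H\{\xi_1,\dots,\xi_m\}$ by equivariance. Then $\theta_\xi$ is the pull-back, by the geodesic projection from $\xi$, of the form associated with a differential $A_\xi(w-\xi)^{-4}dw^2$. The coefficients satisfy
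\[
A_{\xi_j}=r_j^2/4,\qquad|A_{h\xi_j}|=|h'(\xi_j)|^2r_j^2/4 .
\]

Modulo $P_0$, the points of $\Xi$ other than the $\xi_j$ are the points $h\xi_j$, where $h\neq1$ is a reduced word whose first letter is not in $P_0$ and whose last letter is not in $P_j$. Such an $h$ maps $B(\xi_j,4r_j)$ into one of the discs $\overline B(\xi_i,2r_i)$. The images of the annuli $2r_j<|w-\xi_j|<4r_j$ are pairwise disjoint. As $|h'|^2$ is subharmonic, each image has area at least $12\pi r_j^2|h'(\xi_j)|^2$. Comparing areas, these points contribute at most $\frac1{12}\sum r_j^2$ to $\sum|A_\xi|$. Therefore
\begin{equation}\label{eqn:sum}
\Big|\sum_{\xi\in P_0\backslash\Xi}A_\xi\Big|\ge\frac16\sum_jr_j^2 ,
\end{equation}
and the series converges absolutely.

The norm of $\theta_\xi$ at $(w,y)$ is a constant times $|A_\xi|\,y^2/(|w-\xi|^2+y^2)^2$. So $\theta=\sum_{\xi\in\Xi}\theta_\xi$ converges absolutely, and it defines a harmonic form on $\Hy/H$. It is bounded in the cusp $T_0$, and it is $O(y^2)$ near the domain of discontinuity. Moving $\xi_j$ to $\infty$, the same formula shows that $\theta-\theta_{\xi_j}$ is bounded in $T_j$. In particular, $\theta$ is square integrable outside $T_1,\dots,T_m$.

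\medskip\noindent\textbf{Passing to the limit.} Apply Proposition~\ref{Prop:estimate} and Lemmas~\ref{Lemma:extension} and~\ref{Lemma:gauge}, with $s=0$ and $Y=\infty$. They give a harmonic representative $\omega_\nu$ of the deformation of $M_\nu$. Uniformly in $\nu$, it is bounded outside $T_1,\dots,T_m$, and $\omega_\nu-\theta_{\xi_j}$ is bounded in $T_j$.

By Lemma~\ref{Lemma:bochner}(a), the integral of $|\omega_\nu|^2$ outside these $m$ cusps is a boundary term over $m$ fixed tori, so it is uniformly bounded too. Let $\omega_\infty$ be any subsequential limit of the $\omega_\nu$ on $\Hy/H$. Then $\omega_\infty-\theta$ is harmonic and square integrable on a complete manifold. It vanishes, by Lemma~\ref{Lemma:bochner}(a) and Stokes' theorem with cut-off functions. Hence $\omega_\nu\to\theta$.

The integral $\int_{\C/P_0}\tr(\omega_\nu\wedge\mathbf n(w)\,dw)$ depends only on the class of $\omega_\nu$. By \eqref{eqn:variation}, its modulus is $|\dot\tau_\nu|$. We compute the same integral for $\theta$ on the horosphere $y=1$. The projection from $\xi=0$ sends $(w,1)$ to $w'=w+1/\bar w$, so
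\[
\int_\C\tr(\theta_\xi\wedge\mathbf n(w)\,dw)=-A_\xi\int_\C\frac{(w'-w)^2}{w'^4}\,dw'\wedge dw=A_\xi\int_\C\frac{d\bar w\wedge dw}{(1+|w|^2)^4}=\frac{2\pi i}3A_\xi .
\]
By translation, this holds for every $\xi$. Summing over $P_0\backslash\Xi$, and using \eqref{eqn:sum} and \eqref{eqn:vitali}, we get
\[
\lim_{\nu\to\infty}|\dot\tau_\nu|\ge\frac\pi9\sum_jr_j^2\ge\frac{\operatorname{Im}\tau}{288}.
\]
This proves \eqref{eqn:taudot} and Theorem~\ref{Thm:optimal}. \qed

\end{document}
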